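# The optimal contribution of singular fibers to the self-intersection of dualizing sheaves of arithmetic surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a stable arithmetic surface of genus $g\ge 2$ over the integers of a number field. We prove that a non-separating node over a prime $P$ contributes at least $\frac{g-1}{2g+1}\log N(P)$ to the Arakelov self-intersection of the dualizing sheaf, and that a separating node of type $i$ contributes at least $\big(\frac{12i(g-i)}{2g+1}-1\big)\log N(P)$. There is no error term, and none of these coefficients can be increased.

---

Throughout, $f:X\to\operatorname{Spec}(O_K)$ is a stable arithmetic surface over the integers of a number field $K$, with generic fiber $C$ of genus $g\ge2$. We write $\omega^2=(\omega^{Ar}_{X/O_K}\cdot\omega^{Ar}_{X/O_K})$ and $N(P)=\#(O_K/P)$. Lower bounds for $\omega^2$ have long been studied in connection with the Bogomolov conjecture, and it is natural to ask exactly how much the singular fibers must contribute.

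Let $\varepsilon(P)$ and $\varphi(P)$ be Zhang's invariants of the reduction graph at $P$, and let $\varphi(C_\sigma)>0$ be the Zhang–Kawazumi invariant at $\sigma:K\to\mathbb C$ ([Zh1], [Zh3]). Put $\varphi(C)=\sum_P\varphi(P)\log N(P)+\sum_\sigma\varphi(C_\sigma)$. The following is known.

1. Each reducible geometric fiber contributes at least $\log N(P)/6(g-1)$ ([Mo1]; see also [KM]). If all fibers are irreducible, each node contributes at least $\frac{g-1}{3g}\log N(P)$ ([Mo2]).
2. $\omega^2=\omega_a^2+\sum_P\varepsilon(P)\log N(P)$, where the admissible self-intersection $\omega_a^2$ is non-negative ([Zh1]).
3. $\omega_a^2\ge\frac{g-1}{2g+1}\varphi(C)$, with slightly larger constants for $g=3,4$ ([Wi1], improving [dJ]).

Zhang conjectured that $\omega_a^2\ge\frac{2g-2}{2g+1}\varphi(C)$, and proved equality for hyperelliptic curves [Zh3]. The conjecture also holds for curves of large height in a dense open subset of moduli [GZ].

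Let $Y\to X$ be the minimal resolution. A node of $Y_{\overline P}$ has *type* $0$ if it is non-separating. It has type $i$, where $1\le i\le g/2$, if it separates the fiber into parts of arithmetic genera $i$ and $g-i$. Let $\delta_i(P)$ be the number of nodes of type $i$, put $\delta(P)=\sum_i\delta_i(P)$, and set
$$a_0=\frac{g-1}{2g+1},\qquad a_i=\frac{12\,i(g-i)}{2g+1}-1\quad(i\ge1).$$

**Theorem 1.** *Every stable arithmetic surface of genus $g\ge2$ satisfies*
$$\omega^2\ \ge\ \sum_P\Big(\sum_i a_i\,\delta_i(P)\Big)\log N(P)+\frac{g-1}{2g+1}\sum_\sigma\varphi(C_\sigma).$$
*No $a_i$ can be increased, even if the last term is replaced by $-c\,[K:\mathbb Q]$ with $c$ depending on $g$. Moreover, if the geometric fibers of $X$ at $P_1,\dots,P_n$ are reducible, then*
$$\omega^2\ge\frac{3(g-1)}{2g+1}\sum_{j=1}^n\log N(P_j).$$

By [Wi2], the last term of the first inequality exceeds $[K:\mathbb Q]\big(\frac{g(g+2)}{2g+1}-\sum_{j\le g}\frac1j\big)>0$.

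To compare with earlier work, suppose that $X_{\overline P}$ has one node. Then, by [Zh3],
$$(\varepsilon(P),\varphi(P))=\Big(\tfrac{g-1}{3g},\tfrac{g-1}{6g}\Big)\delta_0(P)\quad\text{or}\quad\Big(\tfrac{4i(g-i)}g-1,\tfrac{2i(g-i)}g\Big)\delta_i(P).\tag{$*$}$$
So the general bounds (2) and (3) give the coefficients $\frac{5g+1}{6g}a_0$ and $\frac{5g+1}{6g}(a_i+1)-1$, while $a_0$ and $a_i$ are the values predicted by Zhang's conjecture. Cinkir [Ci] showed that the conjecture would imply the first inequality of Theorem 1. That inequality is the arithmetic counterpart of Moriwaki's sharp slope inequality [Mo3]. Arithmetic slope inequalities with other archimedean terms appear in [Bo] and [Mo4].

We do not prove Zhang's conjecture itself. Our archimedean coefficient is half the conjectured one, and for fibers with several nodes our local term may be smaller than the conjectured one. We make no claim of optimality for the last inequality of Theorem 1.

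We start from one of Wilms's inequalities [Wi1], the Hodge index theorem on $C\times C$ with respect to the theta class. Wilms gives the orthogonal class its admissible metric. We construct other metrics at the bad primes, and estimate their effect using spanning forests. The idea of adding vertical divisors before applying the Hodge index theorem is taken from [Mo1]. The models of $C\times C$ are of the kind used in [GS] and [Zh3].

---

Put $b=1/(g-1)$. Fix a bad prime $P$, and let $G=(V,E)$ be the dual graph of $Y_{\overline P}$. For $v\in V$, let $C_v$ be the corresponding component, $q_v$ its geometric genus, and $k_v=2q_v-2+\operatorname{val}(v)$.

An oriented edge $e$ has boundary $\partial e=e^+-e^-$. Let $\mathcal D(\phi)=\sum_e(\phi(e^+)-\phi(e^-))^2$ be the Dirichlet form, and let $\langle\ ,\ \rangle$ be the dual inner product on divisors of degree zero on $G$. Then $r(v,w)=\|v-w\|^2$ is the effective resistance. We write $r(e)=r(e^+,e^-)$. Let $(\ ,\ )$ be the standard inner product on $\mathbb R^E$, and $\Pi$ the orthogonal projection onto $H_1(G,\mathbb R)$. Then
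$$\langle\partial e,\partial e'\rangle=(e,e')-(\Pi e,\Pi e').$$
We set
$$p_e=(\Pi e,\Pi e)=1-r(e),\qquad m_v=q_v+\frac12\sum_{e\ni v}p_e,$$
so that $\sum_v m_v=g$. For a function $\phi$ on $V$, write $k(\phi)=\sum k_v\phi(v)$ and $m(\phi)=\sum m_v\phi(v)$.

Let $\Gamma$ be the dual graph of $X_{\overline P}$. Its vertices are the $v$ with $k_v>0$. Each of its edges $\gamma$ is a *chain* of $\ell_\gamma$ edges of $G$, with ends $\gamma^\pm$. The vector $\Pi e$ is constant along an oriented chain. Hence, with $r(\gamma)=r(\gamma^+,\gamma^-)$,
$$p_\gamma:=\sum_{e\subset\gamma}p_e=1-r(\gamma)/\ell_\gamma .$$

Give a subgraph of $\Gamma$ a weight proportional to $\prod\ell_\gamma^{-1}$, the product running over its chains, normalized so that the spanning trees have total weight $1$. A *2-forest* is a spanning forest with two components. We use two classical formulas of Kirchhoff:

- $p_\gamma$ is the total weight of the spanning trees omitting $\gamma$;
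- $r(v,w)$ is the total weight of the 2-forests separating $v$ from $w$.

Let $F$ be a 2-forest whose components have vertex sets $U$ and $U'$. Let $n(F)$ be the number of chains joining $U$ to $U'$, and put $k(U)=\sum_{v\in U}k_v$. We define
$$Q(F)=(g+1)b^2k(U)k(U')-n(F),\qquad \beta(P)=\sum_{n(F)\ge2}\operatorname{wt}(F)\max\{Q(F),0\},$$
$$B=\frac{g+1}2\,b^2\sum_{v,w}k_vk_w\,r(v,w)-\sum_\gamma r(\gamma).$$
For a separating chain $\gamma$ of type $i$, put $Q_\gamma=(g+1)b^2(2i-1)(2g-2i-1)-1$.

Let $V_1$ be the set of vertices $v$ of $\Gamma$ such that $k_v=1$, three chains join $v$ to other vertices, and $\Gamma-v$ is connected. For $v\in V_1$, put $c_v=\sum_{\gamma\ni v}\ell_\gamma^{-1}$ and $s_v=\sum_{\gamma\ni v}p_\gamma$.

**Lemma 2.**
$$B\ \ge\ \beta(P)+\sum_{\gamma\ \mathrm{separating}}\ell_\gamma Q_\gamma-\frac{(1-b)^2}2\sum_{v\in V_1}\frac{s_v}{c_v}.$$

*Proof.* Kirchhoff's formula gives $B=\sum_F\operatorname{wt}(F)Q(F)$. The 2-forests with $n(F)=1$ arise by deleting a separating chain $\gamma$ from a spanning tree. For each $\gamma$ they contribute $\ell_\gamma Q_\gamma$.

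Suppose that $n(F)\ge2$, and label the components so that $y=k(U)\le g-1$. Since $U$ is connected, $y-n(F)+2$ is twice the arithmetic genus of the corresponding subcurve. Therefore
$$Q(F)\ge(g+1)b^2\,y(2g-2-y)-y-2 .$$
The right side is concave in $y$. It vanishes at $y=g-1$ and equals $4b^2(g-3)$ at $y=2$. So $Q(F)\ge0$ whenever $y\ge2$.

If $y=1$, then $n(F)=3$ and $U=\{v\}$ with $v\in V_1$. In this case
$$Q(F)=-b^2(g-2)(g-3)\ge-(1-b)^2 .$$
Let $W_v$ be the total weight of the 2-forests with $U=\{v\}$. Adding one chain at $v$ to these forests produces exactly the spanning trees in which $v$ is a leaf, so those trees have total weight $c_vW_v$. Each of them omits two chains at $v$. Hence $2c_vW_v\le s_v$, and the lemma follows. $\square$

---

For Lemmas 3–6 we assume:

**(C)** The components and nodes of all geometric fibers of $Y$ are defined over the residue fields, and the dual graphs have no loops or multiple edges.

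The scheme $Y\times_{O_K}Y$ is regular except at pairs $(e,e')$ of nodes of one fiber. There it has formal equations $z_1z_1'=z_2z_2'=\varpi$, with $\varpi$ a uniformizer. For each such ordered pair, choose orientations of $e$ and $e'$, and blow up $C_{e^+}\times C_{e'^+}$ near that point. We impose one rule: *if $e$ and $e'$ lie on the same chain, they receive opposite directions along it.* This includes the case $e=e'$, where the blow-up agrees with that of the diagonal.

The result is a regular proper scheme $Z$. It is dominated by the projective scheme obtained by blowing up the singular points, so its line bundles define integrable adelic metrics.

The fiber $Z_P$ is a reduced divisor with strict normal crossings. Its components $Z_{vw}$ are blow-ups of $C_v\times C_w$. Its double curves are the strict transforms of $C_v\times\{e\}$ and $\{e\}\times C_v$, together with the exceptional curves
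$$E_{ee'}=Z_{e^-e'^-}\cap Z_{e^+e'^+}.$$
The curve $E_{ee'}$ has degree $-1$ on these two components, and degree $1$ on $Z_{e^+e'^-}$ and $Z_{e^-e'^+}$.

Let $\Delta\subset Z$ be the closure of the diagonal. Over $(e,e)$ there is a chart with $z_1=\lambda z_2'$ and $z_2=\lambda z_1'$, in which $\varpi=\lambda z_1'z_2'$ and $\Delta=\{z_1'=z_2'\}$. This chart and the symmetric one show the following.

- $\Delta$ is the blow-up of $Y$ at the nodes, and $\mathcal O(-\Delta)|_\Delta=\omega_{Y/O_K}(-\sum E_{ee})$.
- $\Delta|_{Z_{vv}}$ is the diagonal $\Delta_v$ of $C_v\times C_v$. For each neighbor $w$ of $v$, it meets $Z_{vw}$ and $Z_{wv}$ once, transversally.
- $\Delta|_{Z_{vw}}=E_{ee}$ if $e$ joins $v$ to $w$, and $\Delta$ misses the remaining components.

For $\psi:V\times V\to\mathbb Q$, write $[\psi]=\sum\psi(v,w)Z_{vw}$. Let $\omega_1,\omega_2$ be the two pull-backs of $\omega_{Y/O_K}$, and let $W=\omega_1+\omega_2$. We set
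$$u_v=v-\frac b2\sum_wk_w\,w,\qquad \tau(v,w)=\frac12\|u_v+u_w\|^2,$$
$$M=bW-\Delta,\qquad T=\big(\tfrac12+b\big)W-\Delta-[\tau].$$

With the orientations chosen for the pair $(e,e')$, put $t_{ee'}=-(\Pi e,\Pi e')$ and $\psi_{\pm\pm}=\psi(e^\pm,e'^\pm)$. Define a quadratic form $\mathcal E=\mathcal E_0+\mathcal E_1$ by
$$\mathcal E_0(\psi)=\sum_vm_v\big(\mathcal D(\psi(v,\cdot))+\mathcal D(\psi(\cdot,v))\big),$$
$$\mathcal E_1(\psi)=\sum_{e,e'}t_{ee'}\big\{(\psi_{+-}-\psi_{--})(\psi_{++}-\psi_{+-})+(\psi_{-+}-\psi_{--})(\psi_{++}-\psi_{-+})\big\}.$$
In Lemmas 3 and 4, intersection numbers are geometric ones in $Z_P$, without the factor $\log N(P)$.

**Lemma 3.** *For every $\psi$ the following hold.*

**3.1.** $T\cdot[\psi]^2=-\mathcal E(\psi)$, *and* $\mathcal E(\psi)\le2\mathcal E_0(\psi)$.

**3.2.** $\displaystyle T\cdot M\cdot[\psi]=b\sum_{v,w}(k_vm_w+k_wm_v)\psi(v,w)-4\sum_vq_v\psi(v,v)-\sum_ep_e\sum_{v,w\in e}\psi(v,w).$

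**3.3.** $\displaystyle -M^2\cdot[\tau]=\frac{g+1}2\,b^2\sum_{v,w}k_vk_w\,r(v,w)-\sum_er(e).$

*Proof.* We first compute the degree of $T$ on three kinds of curves.

We have $\Delta\cdot E_{ee'}=(e,e')$, both sides being $-1$ on the diagonal pairs and $0$ otherwise. Also $[\tau]\cdot E_{ee'}=-\langle\partial e,\partial e'\rangle$. Hence $T\cdot E_{ee'}=t_{ee'}$.

On a general curve $C_v\times\{y\}$ in $Z_{vw}$, the degree of $[\tau]$ is
$$\rho(v,w)=\sum_{v'\sim v}\big(\tau(v',w)-\tau(v,w)\big)=\frac12\sum_{e\ni v}r(e)-1-\mathbf 1_{v=w}+bk_v .$$
Here we used that $\sum_{v'\sim v}\langle v-v',D\rangle$ is the coefficient of $v$ in $D$. So the degree of $T$ on this curve is $(\frac12+b)k_v-\mathbf 1_{v=w}-\rho(v,w)=m_v$. The same holds with the factors exchanged.

Finally,
$$T\cdot\Delta_v=(1+2b)k_v-(2-2q_v)-2\rho(v,v)=4q_v+\sum_{e\ni v}p_e .$$
Since $T\cdot E_{ee}=p_e$, these degrees give 3.2.

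Let $R_{v,e'}$ be the strict transform of $C_v\times\{e'\}$. For $e\ni v$, the curve $E_{ee'}$ lies in exactly one of the two surfaces $Z_{ve'^\pm}$. Averaging the fibers of these two surfaces over the node $e'$, we obtain
$$T\cdot R_{v,e'}=m_v-\frac12\sum_{e\ni v}t_{ee'}.$$
Because $Z_P$ is numerically trivial on itself,
$$-T\cdot[\psi]^2=\sum_R(T\cdot R)(d_R\psi)^2.$$
Here $R$ runs over the double curves, and $d_R\psi$ is the difference of the values of $\psi$ on the two components containing $R$. The terms containing $m_v$ add up to $\mathcal E_0(\psi)$. The coefficient of $t_{ee'}$ is $(\psi_{++}-\psi_{--})^2$ minus half the sum of the squared differences along the four sides of $e\times e'$. This equals the bracket in $\mathcal E_1$.

Each product in that bracket has the form $\alpha\alpha'$, with $\alpha$ a difference along $e$ and $\alpha'$ a difference along $e'$. Since $|t_{ee'}|\le\sqrt{p_ep_{e'}}$, we have $|t_{ee'}\alpha\alpha'|\le\frac12(p_{e'}\alpha^2+p_e\alpha'^2)$. Summing gives $\mathcal E_1\le\mathcal E_0$, which proves 3.1.

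For 3.3, we have $W^2\cdot Z_{vw}=2k_vk_w$ and $W\cdot\Delta\cdot Z_{vw}=2k_v\mathbf 1_{v=w}$. Moreover $\Delta^2\cdot Z_{vv}=\operatorname{val}(v)-k_v$, and $\Delta^2\cdot Z_{vw}=-1$ for adjacent $v,w$. Put $S=\sum k_v\|u_v\|^2$. As $\sum k_vu_v=0$, we get
$$M^2\cdot[\tau]=4bS-(8b+2)S+\sum_er(e),\qquad S=\frac b4\sum_{v,w}k_vk_w\,r(v,w).$$
This is 3.3. $\square$

Number the vertices of each chain $\gamma$ by $0,\dots,\ell_\gamma$. On pairs of vertices of $\gamma$ put
$$h(i,j)=\min\{i,\ j,\ \ell_\gamma-i,\ \ell_\gamma-j\},$$
and put $h=0$ on all other pairs. Let $\partial_\gamma$ be the set of the $4\ell_\gamma$ lattice points on the boundary of $[0,\ell_\gamma]^2$. Define
$$\Lambda(\psi)=b\sum_{v,w}(k_vm_w+k_wm_v)\psi(v,w)-4\sum_vq_v\psi(v,v)-\sum_\gamma\frac{p_\gamma}{\ell_\gamma}\sum_{\partial_\gamma}\psi .$$

**Lemma 4.** *If $\chi=\psi-h$, then*
$$-M^2\cdot[\tau]+2\,T\cdot M\cdot[\chi]+T\cdot[\chi]^2=B+2\Lambda(\psi)-\mathcal E(\psi).$$

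*Proof.* We compute the bilinear form $\mathcal E(h,\psi)$ as a sum over double curves. Fix a chain $\gamma$, and let $\ell=\ell_\gamma$ and $p=p_\gamma/\ell$.

By our rule on orientations, $t_{ee'}=p$ for all $e,e'\subset\gamma$. Also $m_v=p$ at the interior vertices of $\gamma$. So $T\cdot R_{v,e'}=0$ for such $v$ and $e'\subset\gamma$, and likewise with the factors exchanged. Only the curves $E_{ee'}$ contribute, and they join $(i,j+1)$ to $(i+1,j)$.

Along each line $i+j=n$, the function $h$ rises from both ends with slope $1$. Its top is one point if $n$ is even, and two points if $n$ is odd. Summing by parts along these lines shows that $\gamma$ contributes
$$p\Big(\sum_{e\subset\gamma}\sum_{v,w\in e}\psi(v,w)-\sum_{\partial_\gamma}\psi\Big)$$
to $\mathcal E(h,\psi)$, and $p(\ell^2-\ell)$ to $\mathcal E(h)$. By 3.2, it follows that
$$T\cdot M\cdot[\psi]+\mathcal E(h,\psi)=\Lambda(\psi).$$

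We have $\Lambda(h)=0$, because $h$ vanishes whenever one of its arguments is a vertex of $\Gamma$. Therefore
$$2\,T\cdot M\cdot[\chi]+T\cdot[\chi]^2=2\Lambda(\psi)-\mathcal E(\psi)+\sum_\gamma p_\gamma(\ell_\gamma-1).$$
Now add 3.3 and use $\sum_{e\subset\gamma}r(e)-p_\gamma(\ell_\gamma-1)=\ell_\gamma(1-p_\gamma)=r(\gamma)$. $\square$

The next lemma chooses $\psi$. One part of it compensates for the negative term in Lemma 2, and the other part produces the coefficients $a_i$ for $i\ge1$.

**Lemma 5.** *There is a function $\psi:V\times V\to\mathbb Q$ such that*
$$\delta(P)+B+2\Lambda(\psi)-\mathcal E(\psi)\ \ge\ \frac1{a_0}\sum_ia_i\delta_i(P)+\beta(P).$$

*Proof.* Write $(\phi\otimes\phi')(v,w)=\phi(v)\phi'(w)$. If $\phi$ is linear on every chain, then
$$\Lambda(\phi\otimes\phi)=2b\,k(\phi)m(\phi)-4\sum_vq_v\phi(v)^2-\sum_\gamma p_\gamma\big(\phi(\gamma^+)+\phi(\gamma^-)\big)^2,$$
$$\Lambda(\phi\otimes1)=\Lambda(1\otimes\phi)=bg\,k(\phi)-2m(\phi).$$

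For $v\in V_1$, let $\phi_v$ be linear on chains, equal to $1$ at $v$, and equal to $0$ at the other vertices of $\Gamma$. Then $k(\phi_v)=1$, $m(\phi_v)=s_v/2$ and $\mathcal D(\phi_v)=c_v$. So $\Lambda(\phi_v\otimes\phi_v)=-(1-b)s_v$. Put
$$\psi_1=-\sum_{v\in V_1}\alpha_v\,\phi_v\otimes\phi_v,\qquad\alpha_v=\frac{1-b}{2c_v}\ge0.$$
We have $\mathcal D(\phi_v,\phi_w)\le0$ for $v\ne w$, and $0\le\phi_v\le1$. Hence
$$\mathcal E_0(\psi_1)=2\sum_{v,w}\alpha_v\alpha_w\,\mathcal D(\phi_v,\phi_w)\,m(\phi_v\phi_w)\le\sum_v\alpha_v^2c_vs_v .$$
By 3.1, we conclude that
$$2\Lambda(\psi_1)-\mathcal E(\psi_1)\ge\frac{(1-b)^2}2\sum_{v\in V_1}\frac{s_v}{c_v}.\tag{5.1}$$

Next let $\gamma$ be a separating chain of type $i$, and put $x=i(g-i)$. Let $\phi$ be linear on $\gamma$, equal to $(g-i)/g$ on the side of genus $i$, and equal to $-i/g$ on the other side. The two sides have $m$-masses $i$ and $g-i$, and $p_\gamma=0$. Thus
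$$m(\phi)=0,\qquad m(\phi^2)=\frac xg,\qquad k(\phi)=\frac{2i-g}g,\qquad\mathcal D(\phi)=\frac1{\ell_\gamma}.$$
Put $\eta=b(2i-g)/g$ and
$$\psi_\gamma=\ell_\gamma\big(-2\,\phi\otimes\phi+\eta\,(\phi\otimes1+1\otimes\phi)\big).$$
Then $\Lambda(\psi_\gamma)=\mathcal E_0(\psi_\gamma)=\ell_\gamma(8x/g+2g\eta^2)$. Using $(2i-g)^2=g^2-4x$, we find
$$1+Q_\gamma+\frac{8x}g+2g\eta^2=b^2\big((g+1)(4x-2g+1)+8x(g-2)+2g\big)=\frac{12x-2g-1}{g-1}=\frac{a_i}{a_0}.\tag{5.2}$$

Take $\psi=\psi_1+\sum_\gamma\psi_\gamma$. In each variable, $\psi_\gamma$ varies only along $\gamma$, where all the other summands are constant. So the summands are orthogonal for $\mathcal E_0$. If $t_{ee'}\ne0$, then neither $e$ nor $e'$ is separating, and every $\psi_\gamma$ is constant on $e\times e'$. Hence
$$\mathcal E(\psi)=\mathcal E(\psi_1)+\sum_\gamma\mathcal E_0(\psi_\gamma).$$
The assertion now follows from Lemma 2, (5.1) and (5.2). $\square$

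---

We need the arithmetic Hodge index theorem of Yuan and Zhang [YZ] in the following form. Let $\Theta$ be a nef adelic line bundle on a smooth projective geometrically connected surface over $K$, with big underlying bundle. If $M'$ is integrable and its underlying bundle is orthogonal to that of $\Theta$, then $\Theta\cdot M'^2\le0$.

Fix a finite set $\Sigma$ of primes; for Theorem 1 it may be taken empty. Put
$$\Omega=\omega^2-\sum_{P\in\Sigma}\varepsilon(P)\log N(P),$$
$$\Phi=\sum_{P\notin\Sigma}\delta(P)\log N(P)+\sum_{P\in\Sigma}\varphi(P)\log N(P)+\sum_\sigma\varphi(C_\sigma).$$

**Lemma 6.** *For any functions $\chi_P:V\times V\to\mathbb Q$, given at the bad primes $P\notin\Sigma$, we have*
$$\frac\Omega{a_0}\ \ge\ \Phi+\sum_{P\notin\Sigma}\big(-M^2\cdot[\tau]+2\,T\cdot M\cdot[\chi_P]+T\cdot[\chi_P]^2\big)\log N(P).$$

*Proof.* Give $\omega_C$ and $\mathcal O(\Delta)$ the Arakelov metrics at the infinite places and Zhang's admissible metrics at $\Sigma$. At the other primes, use the metrics defined by $Y$ and $Z$. The self-intersection of $\omega_C$ is then $\Omega$.

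At the infinite places and at $\Sigma$, the following facts hold ([Zh1], [Zh3], [dJ]). Adjunction is an isometry. The function $\log\|1_\Delta\|$ has integral $0$ against $c_1(\omega_i)c_1(\omega_j)$ and against $c_1(\omega_i)c_1(\Delta)$. Its integral against $c_1(\Delta)^2$ is $\varphi(C_\sigma)$, respectively $\varphi(P)\log N(P)$.

At the other primes, we have $\mathcal O(-\Delta)|_\Delta=\omega_{Y/O_K}(-\sum E_{ee})$. Restricting to $\Delta$ therefore gives the last three of the arithmetic intersection numbers
$$W^3=12(g-1)\Omega,\qquad W^2\cdot\Delta=4\Omega,\qquad W\cdot\Delta^2=-2\Omega,\qquad\Delta^3=\Omega-\Phi ,$$
and the first follows from the projection formula.

Let
$$\Theta_0=\big(\tfrac12+b\big)W-\Delta-\tfrac12b^2\langle\omega_C,\omega_C\rangle,$$
where the last term is the pull-back of the Deligne pairing, which has arithmetic degree $\Omega$. On the generic fiber, $M^2=2-2g$ and $\Theta_0\cdot M=0$. Arithmetically,
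$$\Theta_0\cdot M^2=\big((\tfrac12+b)(4b-2)-(2b+1)^2+b\big)\Omega+\Phi=-\frac\Omega{a_0}+\Phi .\tag{6.1}$$

Let $j:C\times C\to\operatorname{Jac}(C)$ send $(x,y)$ to $(g-1)(x+y)-\omega_C$. Let $\Theta$ be $b^2$ times the pull-back under $j$ of the symmetric theta bundle, with its canonical metrics. It is nef ([Zh2], [Wi1]). Its underlying bundle is big, since $j$ is generically finite onto its image.

The metrized form of the Faltings–Hriljac theorem (see [dJ], [Wi1]) states that
$$\Theta=-\tfrac12\langle D,D\rangle,\qquad D=x+y-b\,\omega_C,$$
where the Deligne pairing carries Néron's local metrics. These can be computed with admissible metrics. Expanding the pairing, we see that $\Theta$ and $\Theta_0$ have the same underlying bundle, and the same metrics except at the bad primes $P\notin\Sigma$.

At such a prime, Néron's metric is obtained by adding to $D$ a vertical divisor that makes its degree zero on every component. If $x$ and $y$ specialize to smooth points of $C_v$ and $C_w$, this increases $\langle D,D\rangle$ by $\|u_v+u_w\|^2$. So $\Theta_0-\Theta$ is given by a continuous function on the Berkovich space, whose value at the divisorial point of $Z_{vw}$ is $\tau(v,w)$.

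Put $M'=M+\sum_P[\chi_P]$. At $P\notin\Sigma$, the measure $c_1(M')^2$ is supported on these divisorial points, with masses $M'^2\cdot Z_{vw}$. Hence
$$\Theta\cdot M'^2=\Theta_0\cdot M^2+\sum_{P\notin\Sigma}\big(-M^2\cdot[\tau]+2\,T\cdot M\cdot[\chi_P]+T\cdot[\chi_P]^2\big)\log N(P).$$
The left side is at most $0$ by the Hodge index theorem. Together with (6.1), this proves the lemma. $\square$

---

We now come to Theorem 1, which is a consequence of the more precise statement below. Part (A) allows one to choose, at each prime, the larger of our local term and the one given by (2) and (3).

**Theorem 7.**

**(A)** *For every stable arithmetic surface of genus $g\ge2$ and every finite set $\Sigma$ of primes,*
$$\begin{aligned}\omega^2\ \ge\ &\sum_{P\notin\Sigma}\Big(\sum_ia_i\delta_i(P)+a_0\beta(P)\Big)\log N(P)\\&+\sum_{P\in\Sigma}\big(\varepsilon(P)+a_0\varphi(P)\big)\log N(P)+a_0\sum_\sigma\varphi(C_\sigma).\end{aligned}$$

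**(B)** *If $X_{\overline P}$ is reducible, then $\sum_ia_i\delta_i(P)+a_0\beta(P)\ge3a_0$.*

**(C)** *For each $g\ge2$ and $0\le i\le g/2$, there is a sequence of stable arithmetic surfaces of genus $g$, over number fields $K_n$, along which*
$$\frac1{[K_n:\mathbb Q]}\Big(\omega^2-\sum_P\sum_ja_j\delta_j(P)\log N(P)\Big)$$
*is bounded, while $\frac1{[K_n:\mathbb Q]}\sum_P\delta_i(P)\log N(P)$ tends to infinity.*

*Proof.* We begin with (A). The local invariants $\delta_i,\beta,\varepsilon,\varphi$ are homogeneous of degree one in the lengths $\ell_\gamma$. So a finite extension of $K$ multiplies both sides by its degree, provided that $\Sigma$ is replaced by the set of primes above it. After such an extension, all components and nodes are rational and all $\ell_\gamma\ge3$. Thus we may assume that condition (C) holds.

At each bad prime $P\notin\Sigma$, take $\psi$ from Lemma 5 and put $\chi_P=\psi-h$. Lemmas 4, 5 and 6 then give (A).

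For (B), note that $a_i\ge a_1=\frac{10g-13}{2g+1}\ge3a_0$ for $i\ge1$. So we may assume that there is no separating node and that $\delta_0(P)\le2$. Then $\Gamma$ consists of two vertices joined by two chains of length $1$. It has one 2-forest $F$, of weight $\frac12$. Both numbers $k_v$ are even and positive, so $g\ge3$ and
$$Q(F)\ge4b^2(g+1)(g-2)-2\ge2 .$$
Hence $\beta(P)\ge1$, which gives (B).

For part (C), put $\nu=2$ if $i=0$, and $\nu=2i+1$ otherwise. Consider the curves
$$C_t:\quad y^2=\prod_{j=1}^{2g+2}(x-\alpha_j-jt),$$
where $\alpha_1=\dots=\alpha_\nu=0$ and the other $\alpha_j$ are general integers. The $j$-th and $l$-th roots coincide at one value $t_{jl}$ of $t$. These values are $0$ for $j,l\le\nu$, and the remaining ones are non-zero and pairwise distinct.

Let $S$ be a finite set of rational primes containing all $p\le2g+2$, outside which the distinct values $t_{jl}$ are integral and remain distinct modulo $p$. Choose a rational number $t_0$ different from all $t_{jl}$. By weak approximation, there are distinct rational numbers $t_n$ converging to $t_0$ at every place in $S\cup\{\infty\}$. Let $K_n$ be a number field over which $C_{t_n}$ has stable reduction.

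Let $p\notin S$. If $p$ divides the denominator of $t_n$, all differences of roots have the same valuation, and the stable fiber is smooth. Otherwise at most one group of roots coalesces modulo $p$. This group is either a pair or the first $\nu$ roots, and all distances within it are equal. So the stable fiber has at most one node. If $p$ divides the numerator $u_n$ of $t_n$, this node has type $i$. Its thickness, normalized by $\operatorname{ord}_p(p)=1$, is $2\operatorname{ord}_p(u_n)$ for $i=0$ and $\frac12\operatorname{ord}_p(u_n)$ for $i\ge1$.

We have $|u_n|\to\infty$, while $\operatorname{ord}_p(u_n)$ stays bounded for $p\in S$. This proves the second assertion of (C).

Since $C_{t_n}$ is hyperelliptic, [Zh3, Corollary 1.3.3] gives
$$\omega^2=\sum_P\big(\varepsilon(P)+2a_0\varphi(P)\big)\log N(P)+2a_0\sum_\sigma\varphi(C_{t_n,\sigma}).$$
For $P$ not above $S$, formula $(*)$ shows that $\varepsilon(P)+2a_0\varphi(P)=\sum_ja_j\delta_j(P)$. At the places above $S\cup\{\infty\}$, the normalized local invariants are continuous functions of $t$ near $t_0$, so they stay bounded along the sequence. This proves the first assertion of (C). $\square$

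Taking $\Sigma=\emptyset$ in (A) gives the first inequality of Theorem 1, and together with (B) it gives the last one. Part (C) shows that no $a_i$ can be increased.
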